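\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\GR}{\Gamma_{\mathbb{R}}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Rankin-Selberg $L$-functions beyond the second moment]{Rankin-Selberg $L$-functions on $GL(n)$ beyond the second moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the central values $L(f\times\bar g,1/2)$ for Hecke-Maa{\ss} cusp forms on $GL(n)$, $n\geq 3$, whose spectral parameters have size $T$, are in generic position, and lie a bounded distance apart. For all $f$ outside a set of density $T^{-\delta}$ we break the convexity bound for every $g$, including $g=f$. For every $f$ we evaluate a first moment and show that a proportion $T^{-\varepsilon}$ of the central values do not vanish.
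\end{abstract}

\maketitle

\section{Introduction}

The Rankin-Selberg $L$-function of two cusp forms is particularly hard to estimate when the forms have almost the same spectral parameter. The conductor is then unusually small, and a subconvex bound amounts to an equidistribution statement, with a power saving, for the product of the two forms. This case is excluded from the subconvexity theorem of Hu, Michel and Nelson \cite{HMN} on $GL(2)$, and the recent effective forms of quantum unique ergodicity on the modular surface \cite{Hu, Ze} save a power of a logarithm. In higher rank, Nelson's bounds for standard $L$-functions \cite{Ne} assume that the conductor does not drop, and the available individual bound is the logarithmic saving of Soundararajan and Thorner \cite{ST}.\\

Blomer \cite{Bl1} found that the second moment in this situation can be bounded in every rank by a period integral. To state his result we fix $n\geq 3$ and $\eta,\Delta>0$, on which implied constants may depend, and put
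\begin{displaymath}
d=\frac{n(n-1)}{2},\qquad \mathfrak{a}=\{\nu\in i\R^n \mid \nu_1+\ldots+\nu_n=0\}.
\end{displaymath}
Throughout, $\nu\in\mathfrak a$ has sufficiently large norm $T=\|\nu\|$ and is \emph{generic}, meaning that $|\nu_j-\nu_k|\geq\eta T$ for $j\neq k$. Let $\F=\F(\nu)$ be the set of Hecke-Maa{\ss} cusp forms\footnote{For odd $n$ these are all the Hecke-Maa{\ss} cusp forms for $SL_n(\Z)$, and for even $n$ they are the even ones.} $g$ for $GL_n(\Z)$ whose Langlands parameter $\mu_g$, suitably ordered, satisfies $\|\mu_g-\nu\|\leq\Delta$. We shall see in Section 4 that
\begin{equation}\label{count}
T^d(\log T)^{-A}\ll |\F|\ll T^{d+\varepsilon}
\end{equation}
for some $A=A(n)$. For $f,g\in\F$ the conductor of $L(f\times\bar g,s)$ is $\asymp T^{2d}$, so the convexity bound is $T^{d/2+\varepsilon}$. Blomer's theorem says that
\begin{equation}\label{blomer}
\sum_{g\in\F}|L(f\times\bar g,1/2)|^2\ll T^{d+\varepsilon}
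\end{equation}
for each $f\in\F$. Humphries and Khan \cite{HK} refined its holomorphic analogue on $GL(2)$ to an asymptotic formula, and the method has been developed for fixed $f$ in \cite{Ja, DJN}.

The bound \eqref{blomer} leaves open the possibility that for each $f$ one term carries the whole sum, so that the convexity bound is attained and the other central values vanish. We show that the first does not happen for almost any $f$, and that the second never happens.

\begin{theorem}\label{thm1}
There is $\delta=\delta(n)>0$ such that all but $O(T^{d-\delta})$ forms $f\in\F$ satisfy
\begin{displaymath}
\max_{g\in\F}|L(f\times\bar g,1/2)|\leq T^{d/2-\delta}.
\end{displaymath}
\end{theorem}

The maximum includes $g=f$, and $L(f\times\bar f,s)=\zeta(s)L(\mathrm{Ad}\,f,s)$.

\begin{cor}
The subconvex bound $L(\mathrm{Ad}\,f,1/2)\ll T^{d/2-\delta}$ holds for all but $O(T^{d-\delta})$ forms $f\in\F$.
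\end{cor}

Subconvexity for almost all members of a family is usually deduced from a moment or from a zero density theorem such as \cite{BTZ}. If one of the two factors is kept fixed, this leaves at least one possible exception $g$ for each $f$, and so says nothing about the diagonal or the maximum. For $n=2$ one can treat the adjoint lifts as a family on $GL(3)$, or use \cite{LS}, and the exceptional set is then much smaller. For the forms considered here no adjoint lift is known, and to our knowledge Theorem \ref{thm1} is the first power saving for a density one set of adjoint $L$-functions in arbitrary rank. It falls short of the natural goal, since we do not show that the exceptional set is empty.\\

Our second result has no exceptional set. Put $\mathcal{L}_f=L(f\times\bar f,1+1/\log T)$. This is $O(T^\varepsilon)$ by \cite{Li}, and at most a power of $\log T$ if $f$ satisfies the Ramanujan conjecture.

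\begin{theorem}\label{thm2}
Let $f$ be a Hecke-Maa{\ss} cusp form with generic parameter $\nu$. Then
\begin{displaymath}
\#\{g\in\F(\nu) : |L(f\times\bar g,1/2)|\geq 1\}\gg \frac{T^d}{\mathcal{L}_f(\log T)^A}\gg T^{d-\varepsilon}
\end{displaymath}
for some $A=A(n)$.
\end{theorem}

In particular \eqref{blomer} is sharp, and for $0<k\leq 2$ the mean of $|L(f\times\bar g,1/2)|^k$ over $\F$ is $T^{o(1)}$. The non-vanishing theorems in arbitrary rank in \cite{JN1, JN2} concern fixed forms and long families of twists. Here both factors vary, and the window has bounded radius. Theorem \ref{thm2} comes from a first moment.

\begin{theorem}\label{thm3}
Let $f$ be as in Theorem \ref{thm2}, and let $\omega(g)\geq 0$ be the weight defined in \eqref{omega}. Then
\begin{displaymath}
\sum_{g\in\F}\omega(g)L(f\times\bar g,1/2)=\Bigl(2\zeta(n/2)+O\bigl((\log T)^{-1/2}\bigr)\Bigr)\sum_{g\in\F}\omega(g).
\end{displaymath}
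\end{theorem}

The weight $\omega(g)$ is the usual harmonic weight $1/L(\mathrm{Ad}\,g,1)$ times a smooth bump function of $\mu_g$ centred at $\nu$. A version with a power saving error term is given in \eqref{first}.\\

All proofs start from Blomer's period $\langle Ef,g\rangle$, where $E$ is a degenerate Eisenstein series. For Theorem \ref{thm1} we amplify twice. The first amplifier is attached to $g$ and, as in \cite{MV}, reduces the problem to the equidistribution of products of translates of $f$. The second, much longer one is attached to $f$ and proves this equidistribution in mean square. The use of Hecke operators in place of the wave group in quantum ergodicity goes back to \cite{BLL}; using many primes at once gives a power saving. For Theorems \ref{thm2} and \ref{thm3} we observe that $Ef$ has substantial mass high in the cusp, where it is explicit, and we detect this mass with a Poincar\'e series. This is a case of the Kuznetsov formula with trivial geometric side (compare \cite{Bl2} for $n=3$). The continuous spectrum is removed by an idea of Lindenstrauss and Venkatesh \cite{LV}.

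The letter $c$ denotes small positive constants, not always the same.

\section{Automorphic forms on $GL(n)$}

Let $G=PGL_n$, with upper triangular Borel subgroup $B$ and unipotent radical $N$, and let $K=K_\infty K_{\rm fin}$ be the standard maximal compact subgroup of $G(\A)$. We regard Maa{\ss} forms as right $K$-invariant functions on $X=G(\Q)\backslash G(\A)$ and write $R(a)$ for right translation by $a$. For $x\in N(\A)\diag(t_1,\ldots,t_n)K$ put
\begin{displaymath}
y_i=|t_{n-i}/t_{n-i+1}|,\qquad D=\prod_{i=1}^{n-1}y_i^{n-i},\qquad \tilde D=\prod_{i=1}^{n-1}y_i^{i}.
\end{displaymath}
The involution $\tilde y=(y_{n-1},\ldots,y_1)$ exchanges $D$ and $\tilde D$. Every point of $X$ has a representative in the Siegel set, where $y_i\geq\sqrt3/2$ for all $i$. We give volume one to $N(\Q)\backslash N(\A)$ and to each $N(\Q_p)\backslash N(\Q_p)K_p$, and equip $N(\R)\backslash G(\R)/K_\infty$ with $d^*y=\delta_B(y)^{-1}\prod dy_i/y_i$, where $\delta_B(y)=\prod y_i^{i(n-i)}$.

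The parameter $\mu$ of a unitary spherical representation of $G(\R)$ has bounded real part, and $-\bar\mu$ is a permutation of $\mu$. If $\mu\notin\mathfrak a$, two of its coordinates therefore have the same imaginary part, so that
\begin{equation}\label{nontemp}
\|w\mu-\nu\|\gg T\quad\text{for all }w\in S_n.
\end{equation}
In particular all forms in $\F$ are tempered at infinity. We fix a smooth radial probability density supported in the ball of radius $1/2$ in $\{x\in\R^n\mid \sum x_j=0\}$, and let $\kappa$ be the square of its Laplace transform. This is a Paley-Wiener function of exponential type at most $1$. On $\mathfrak a$ we have $0\leq\kappa\leq1$, the value $1$ is attained only at the non-degenerate maximum $0$, and $\kappa\geq 1/2$ on the unit ball.\\

Let $\psi$ be the standard generic character of $N(\Q)\backslash N(\A)$. For $\mu\in\mathfrak a$ let $W_\mu$ be the completed Whittaker function \cite[Section 5]{Go} divided by $\prod_{j<k}|\GR(1+\mu_j-\mu_k)|$, where $\GR(s)=\pi^{-s/2}\Gamma(s/2)$. It is symmetric in $\mu$ and satisfies $W_\mu(\tilde y)=\overline{W_\mu(y)}$. Stade's formula \cite{St} states that
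\begin{equation}\label{stade}
\begin{split}
S(s;\nu,\mu)&:=\int W_\nu\overline{W_\mu}\,D^s\,d^*y\\
&\phantom{:}=\frac{c_n\prod_{j,k}\GR(s+\nu_j-\mu_k)}{\GR(ns)\prod_{j<k}|\GR(1+\nu_j-\nu_k)\GR(1+\mu_j-\mu_k)|}
\end{split}
\end{equation}
with $c_n>0$. The integral converges absolutely for $\Re s>0$, by Landau's lemma if $\mu=\nu$ and by Cauchy-Schwarz in general. For $\mu,\mu'=\nu+O(1)$ and $1/4\leq s\leq 3/2$, Stirling's formula gives
\begin{equation}\label{size}
|S(s;\mu',\mu)|\asymp T^{d(s-1)}.
\end{equation}
We abbreviate $S(\mu)=S(1/2;\nu,\mu)$. Clearly $S(\nu)>0$. For $\mu=\nu+O(1)$ the derivative of the argument of the numerator in \eqref{stade} with respect to $\Im\mu_k$ is $-\frac{n-1}{2}\log T+O(1)$. The leading term is independent of $k$, and $\sum\mu_k=0$. Hence
\begin{equation}\label{phase}
\overline{S(\mu)}/S(\mu)=1+O(\|\mu-\nu\|).
\end{equation}

We normalize $g\in\F$ so that its Whittaker coefficient is $W_g=W_{\mu_g}\prod_pW_{g,p}$ with $W_{g,p}(1)=1$. Let $\mathsf P$ be the parabolic subgroup of type $(n-1,1)$, let $\xi(s)=\GR(s)\zeta(s)$, and put
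\begin{displaymath}
E^*(x,s)=\xi(ns)\sum_{\gamma\in\mathsf P(\Q)\backslash G(\Q)}D(\gamma x)^s,\qquad E=E^*(.,1/2),
\end{displaymath}
the latter by analytic continuation. Rankin-Selberg unfolding gives
\begin{equation}\label{unfold}
\langle E^*(.,s)f,g\rangle=\GR(ns)L(f\times\bar g,s)S(s;\mu_f,\mu_g).
\end{equation}
By \cite[Theorem 2]{Li}, $L(g\times\bar g,s)\ll T^\varepsilon$ in $\Re s\geq1+\varepsilon$, so that $(s-1)L(g\times\bar g,s)$ satisfies the convexity bound. Taking residues in \eqref{unfold}, we obtain
\begin{equation}\label{norm}
\|g\|^2\asymp\underset{s=1}{\rm res}\,L(g\times\bar g,s)\ll T^\varepsilon,\qquad \mathcal{L}_g\ll T^\varepsilon.
\end{equation}

The next lemma sharpens \cite[Lemma 1]{Bl1} to an asymptotic formula.

\begin{lemma}\label{eis}
If $y_i\geq\sqrt3/2$ for all $i$, then
\begin{displaymath}
E=\xi(n/2)\bigl(D^{1/2}+\tilde D^{1/2}\bigr)+O\Bigl(\bigl((D/y_1)^{1/2}+(\tilde D/y_{n-1})^{1/2}\bigr)\log(2+D)\Bigr).
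\end{displaymath}
\end{lemma}

\textbf{Proof.} After translating by $B(\Q)$ and $K$ we may assume $x\in G(\R)$. The lattice $\Lambda$ spanned by the rows of $x$, scaled to covolume one, has a basis with Gram-Schmidt lengths $r_1=D^{-1/n}$ and $r_{i+1}=y_ir_i$. Let $\Theta(t)=\sum_{v\in\Lambda}e^{-\pi t^2|v|^2}$, and let $\theta$ be the corresponding series for $\Z$. Riemann's method of continuation gives
\begin{equation}\label{theta}
E(x)=\int_0^\infty\bigl(\Theta(t)-1-t^{-n}\bigr)t^{n/2}\frac{dt}{t}.
\end{equation}
By Poisson summation a shifted Gaussian sum is at most the unshifted one. Summing over one coordinate at a time, we find
\begin{displaymath}
0\leq\Theta(t)-\theta(tr_1)\leq\theta(tr_1)\Bigl(\prod_{i\geq2}\theta(tr_i)-1\Bigr)\ll t^{-n/2}U(t)e^{-c(tr_2)^2},
\end{displaymath}
where
\begin{displaymath}
U(t)=t^{n/2}\prod_i\max\Bigl(1,\frac1{tr_i}\Bigr)=\prod_i\max\Bigl(tr_i,\frac{1}{tr_i}\Bigr)^{1/2}.
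\end{displaymath}
Note that $U(t)\geq t^{\pm n/2}$ and $U(1/r_2)\asymp D^{1/2}y_1^{1-n/2}$. Since $n\geq3$ and $\theta(u)-1\leq 1/u$, the range $t\geq1/r_2$ contributes
\begin{displaymath}
\int_0^\infty(\theta(tr_1)-1)t^{n/2}\frac{dt}t+O\bigl(U(1/r_2)\bigr)=\xi(n/2)D^{1/2}+O\bigl((D/y_1)^{1/2}\bigr)
\end{displaymath}
to \eqref{theta}. The substitution $t\mapsto1/t$ replaces $\Lambda$ by its dual and $y$ by $\tilde y$, so the range $t\leq1/r_{n-1}$ gives the corresponding expression with $\tilde D$ and $y_{n-1}$. Between $1/r_{n-1}$ and $1/r_2$ the integrand is $O(U(t))$. This range has logarithmic length $O(\log(2+D))$, and $U$ is largest at one of its endpoints because $\log U$ is convex in $\log t$. \qed\\

Let $\hgt(x)$ be the maximum of $D(\gamma x)$ and $\tilde D(\gamma x)$ over $\gamma\in G(\Q)$. Thus $\hgt(x)^{-1/n}$ is the length of a shortest non-zero vector in $\Lambda$ or its dual, and $\hgt\gg1$. By Lemma \ref{eis},
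\begin{equation}\label{Ebound}
E\ll\hgt^{1/2}\log(2+\hgt).
\end{equation}
Siegel's mean value theorem shows that $\{\hgt>Y\}$ has volume $O(1/Y)$ and, by \eqref{theta}, that $E$ has mean zero. Hence
\begin{equation}\label{mean}
\int_{\hgt\leq Y}E(x)\,dx\ll Y^{-1/3}.
\end{equation}
As in \cite{Bl1}, we majorize $\hgt^s$ with $s=1+1/\log T$ by a multiple of the sum of $E^*(.,s)$ and its dual. Then \eqref{size}, \eqref{unfold} and \eqref{Ebound} give
\begin{equation}\label{Ef}
\int_X\hgt^{1+1/\log T}|f|^2\,dx\ll\mathcal{L}_f,\qquad \|Ef\|^2\ll\mathcal{L}_f(\log T)^2\qquad(f\in\F).
\end{equation}

Finally we locate the mass of the Whittaker function. Let
\begin{displaymath}
\Omega=\{y\mid T^{1/2}\leq y_i\leq T^2\text{ for all }i\}.
\end{displaymath}

\begin{lemma}\label{whit}
For $s\in\{1/2,1\}$, the complement of $\Omega$ has mass $O(T^{-c})$ with respect to the probability measure $m=S(s;\nu,\nu)^{-1}|W_\nu|^2D^sd^*y$.
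\end{lemma}

\textbf{Proof.} By \eqref{size} we have $\int D^{-1/4}dm\asymp T^{-d/4}$, so $D\geq T^{d-1/4}$ outside a set of mass $O(T^{-1/16})$.

In the Euclidean coordinates $\log t_j$, the Laplace equation for $w=\delta_B^{-1/2}W_\nu$ reads
$\nabla^2w=(8\pi^2\sum_iy_i^2-T^2)w$. Therefore
\begin{displaymath}
\nabla^2|w|^2\geq2\Bigl(8\pi^2\sum_iy_i^2-T^2\Bigr)|w|^2.
\end{displaymath}
We multiply by $\chi D^s$, where $\chi$ is a smooth compactly supported cutoff with bounded derivatives, and integrate by parts. We have $\nabla^2(\chi D^s)\ll D^s$, so letting $\chi$ tend to $1$ gives $\int y_i^2dm\ll T^2$. Hence all $y_i$ are at most $T^{1+1/(4d)}$ outside a set of mass $O(T^{-1/(2d)})$. The exponents in $D=\prod y_j^{n-j}$ add up to $d$. Off the two exceptional sets we thus have $y_i^{n-i}\geq T^{n-i-1/2}$, and so $y\in\Omega$. \qed

\section{Proof of Theorem 1}

Write $u_f=f/\|f\|$. The \emph{degree} of $a\in G(\A_{\rm fin})$ is the index $[\hat\Z^n:a\hat\Z^n]$, computed with a primitive integral representative of $a$. Our first lemma says that distinct Hecke translates are nearly orthogonal on average over $\F$.

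\begin{lemma}\label{pretrace}
There is $c_1=c_1(n)>0$ with the following property. Let $Z=T^{c_1}$, and let $\mathcal A\subseteq G(\A_{\rm fin})$ be a set of elements of degree at most $Z$ that are distinct modulo $K_{\rm fin}$. For $a\in\mathcal A$ let $b_a$ be a measurable function on $X$, bounded by $Z$ and supported on $\{\hgt\leq Z\}$. Then
\begin{displaymath}
\sum_{f\in\F}\Bigl\|\sum_{a\in\mathcal A}b_a\,R(a)u_f\Bigr\|^2\ll T^d\Bigl(1+\sum_{a\in\mathcal A}\|b_a\|^2\Bigr).
\end{displaymath}
\end{lemma}

\textbf{Proof.} Let $k_1$ be the bi-$K_\infty$-invariant function on $G(\R)$ with spherical transform $\sum_{w\in S_n}\kappa((w\mu-\nu)/\Delta)$, and let $k=k_1*k_1^*$. By the Paley-Wiener theorem \cite[Ch.\ IV]{He}, $k$ is supported in a fixed compact set. On such a set the spherical function with parameter $\mu\in\mathfrak a$ is $O((1+\|\mu\|\,{\rm dist}(x,K_\infty))^{-1/2})$, by \cite[Theorem 2]{BP}. The inversion formula therefore gives
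\begin{equation}\label{kernel}
k(x)\ll T^d\bigl(1+T\,{\rm dist}(x,K_\infty)\bigr)^{-1/2}.
\end{equation}
We represent a point of $X$ by $x=(x_\infty,x_{\rm fin})$ with $x_\infty$ in the Siegel set and $x_{\rm fin}\in K_{\rm fin}$. Bessel's inequality, applied to the automorphic kernel of $k_1$, shows that
\begin{displaymath}
\sum_{f\in\F}\Bigl|\sum_ab_a(x)u_f(xa)\Bigr|^2\ll\sum_{a,a'}|b_a(x)b_{a'}(x)|\sum_{\substack{\gamma\in G(\Q)\\ x_{\rm fin}^{-1}\gamma x_{\rm fin}\in aK_{\rm fin}a'^{-1}}}|k(x_\infty^{-1}\gamma x_\infty)|.
\end{displaymath}
We integrate over $x$. The term $\gamma=1$ occurs only for $a=a'$ and contributes $O(T^d\sum\|b_a\|^2)$.

Every other $\gamma$ that occurs is represented by a non-scalar integral matrix of determinant $Z^{O(1)}$. Its entries are also $Z^{O(1)}$, because $\hgt(x)\leq Z$. So there are $Z^{O(1)}$ such $\gamma$ in all. Fix one of them, and put $M=x_\infty x_\infty^t$ with $x_\infty$ scaled so that $1\leq\det M\leq2$. If ${\rm dist}(x_\infty^{-1}\gamma x_\infty,K_\infty)\leq T^{-1/2}$, then
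\begin{displaymath}
\gamma M\gamma^t-|\det\gamma|^{2/n}M\ll T^{-1/2}Z^{O(1)}.
\end{displaymath}
The map $M\mapsto\gamma M\gamma^t$ on symmetric matrices is integral and non-scalar, so its distance from the scalar maps is $\gg1$. Thus $M$ lies in a slab of width $T^{-1/2}Z^{O(1)}$ inside a ball of radius $Z^{O(1)}$, and the set of such $x$ has measure $O(T^{-1/2}Z^{O(1)})$. Outside this set \eqref{kernel} saves a factor $T^{1/4}$. The terms $\gamma\neq1$ therefore contribute $O(T^{d-1/4}Z^{O(1)})$, which is $O(T^d)$ if $c_1$ is small. \qed\\

Let $A_a$ denote the average of $R(a')$ over $a'\in KaK$, and let $T_p$ be the Hecke operator attached to $\diag(p,1,\ldots,1)\in G(\Q_p)$. It is $p^{-(n-1)/2}$ times a sum over $\varrho_pp^{n-1}$ cosets, where $1\leq\varrho_p\leq2$. We have $T_pf=\lambda_f(p)f$ and $T_p^*f=\overline{\lambda_f(p)}f$. Two distinct sublattices of index $p$ generate the lattice containing them. Hence, for $K_p$-invariant functions $\Phi$ and $u$,
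\begin{equation}\label{backtrack}
T_p^*(\Phi\,T_pu)=\varrho_p\Phi_p\,u+p^{1-n}\sum_{a}\Phi_a\,R(a)u.
\end{equation}
Here $\Phi_p$ is the average of $\Phi$ over the cosets defining $T_p^*$, the sum runs over the $O(p^{2n-2})$ cosets in $K_p\diag(p,1,\ldots,1,p^{-1})K_p$, and each $\Phi_a$ is a translate of $\Phi$.

We also need the following consequence of \cite{Oh} and strong approximation (see \cite{COU}). If $\Phi,\Phi'\in L^2(X)$ are $K_p$-invariant and $\Phi$ is orthogonal to all characters $\chi\circ\det$, then
\begin{equation}\label{mixing}
\langle R(a)\Phi,\Phi'\rangle\ll p^{-1/3}\|\Phi\|\,\|\Phi'\|\qquad(a\in G(\Q_p)\setminus K_p).
\end{equation}

We write $p\sim P$ for the primes $P<p\leq2P$, and $\pi_P$ for their number. We call $f$ \emph{typical at $P$} if
\begin{displaymath}
\frac{\pi_P}2\leq\sum_{p\sim P}|\lambda_f(p)|^2\leq3\pi_P.
\end{displaymath}

\begin{lemma}\label{variance}
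There is $c_2=c_2(n)>0$ such that the following holds for $2\leq Y\leq Q\leq T^{c_2}$.

{\rm (a)} We have
\begin{displaymath}
\sum_{f\text{ not typical at }Q}\ \int_{\hgt\leq Y}|u_f|^2\,dx\ll\frac{T^d}{\pi_Q}.
\end{displaymath}

{\rm (b)} Let $a\in G(\A_{\rm fin})$ be diagonal of degree at most $Q$. Let $\Phi\ll1$ be a function of mean zero on $X$, supported on $\{\hgt\leq Y\}$ and invariant under $K\cap aKa^{-1}$. Then
\begin{displaymath}
\sum_{f\in\F}|\langle\Phi\,R(a)u_f,u_f\rangle|^2\ll T^dQ^{-1/2}.
\end{displaymath}
\end{lemma}

\textbf{Proof.} All degrees, heights and coefficients below are $Q^{O(1)}$, so Lemma \ref{pretrace} applies if $c_2$ is small. Taking $\Phi=1$ in \eqref{backtrack} and summing over $p\sim Q$, we obtain
\begin{displaymath}
\sum_{f\in\F}\Bigl|\sum_{p\sim Q}\bigl(|\lambda_f(p)|^2-\varrho_p\bigr)\Bigr|^2\int_{\hgt\leq Y}|u_f|^2\,dx\ll T^d\pi_Q.
\end{displaymath}
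This proves (a).

In (b), the forms that are not typical at $Q$ contribute $O(T^d/\pi_Q)$, by (a) and Cauchy-Schwarz. For $p\sim Q$ the functions $\Phi$ and $R(a)u_f$ are $K_p$-invariant, and
\begin{displaymath}
\langle\Phi R(a)u_f,u_f\rangle\sum_{p\sim Q}|\lambda_f(p)|^2=\Bigl\langle\sum_{p\sim Q}T_p^*\bigl(\Phi\,T_pR(a)u_f\bigr),u_f\Bigr\rangle.
\end{displaymath}
By Cauchy-Schwarz, \eqref{backtrack} and Lemma \ref{pretrace}, the typical forms therefore contribute
\begin{displaymath}
\ll\frac{T^d}{\pi_Q^2}\Bigl(\pi_Q+\Bigl\|\sum_{p\sim Q}\varrho_p\Phi_p\Bigr\|^2\Bigr).
\end{displaymath}
The function $\Phi$ has mean zero and is invariant under the diagonal matrices in $K$, so it is orthogonal to every $\chi\circ\det$. Hence $\|\Phi_p\|\ll p^{-1/3}$ by \eqref{mixing}, and (b) follows. \qed\\

We can now prove Theorem \ref{thm1}. Define $Q$, $P$, $Y$ by
\begin{displaymath}
Q=T^{c_2}=P^{4n+2},\qquad P=Y^8,
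\end{displaymath}
and let $\Psi$ be the restriction of $E$ to $\{\hgt\leq Y\}$, extended by zero. It is real, $K$-invariant and $O(Y)$. On the complement we have $E\ll Y^{-1/3}\hgt$. By \eqref{size}, \eqref{unfold}, \eqref{norm} and \eqref{Ef},
\begin{equation}\label{reduce}
T^{-d/2}|L(f\times\bar g,1/2)|\asymp|\langle Ef,g\rangle|\ll T^\varepsilon\bigl(|\langle\Psi u_f,u_g\rangle|+Y^{-1/3}\bigr)
\end{equation}
for all $f,g\in\F$. We shall show that all but $O(T^dY^{-4})$ forms $f$ satisfy
\begin{equation}\label{goal}
\langle\Psi u_f,u_g\rangle\ll Y^{-1/3}\quad\text{for all }g\in\F.
\end{equation}
The theorem then follows with $T^\delta=Y^{1/4}$.

Consider first the pairs $(f,g)$ in which one of the forms is not typical at $P$. By Bessel's inequality in the other variable and Lemma \ref{variance}(a), the sum of $|\langle\Psi u_f,u_g\rangle|^2$ over these pairs is $O(T^dY^2/\pi_P)=O(T^dY^{-5})$. So only $O(T^dY^{-4})$ of them violate \eqref{goal}, and we discard the forms $f$ that occur in those.

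Now let $f$ and $g$ be typical at $P$, and put $\mathcal M_f(p,q)=\langle T_p(\Psi u_f),T_q(\Psi u_f)\rangle$. Then
\begin{equation}\label{amp}
\begin{split}
\pi_P^2\,|\langle\Psi u_f,u_g\rangle|^2&\ll\Bigl|\Bigl\langle\sum_{p\sim P}\overline{\lambda_g(p)}\,T_p(\Psi u_f),u_g\Bigr\rangle\Bigr|^2\\
&\leq\sum_{p,q\sim P}\overline{\lambda_g(p)}\lambda_g(q)\mathcal M_f(p,q)\ll\pi_P\Bigl(\sum_{p,q\sim P}|\mathcal M_f(p,q)|^2\Bigr)^{1/2}.
\end{split}
\end{equation}
The right hand side no longer depends on $g$. To evaluate it, write
\begin{displaymath}
T_q^*T_p=\varrho_p\delta_{p=q}+\sigma_{pq}A_{a},\qquad\sigma_{pq}\ll P^{n-1},
\end{displaymath}
where $a=a_{pq}$ is the product of $\diag(p,1,\ldots,1)\in G(\Q_p)$ and $\diag(1,\ldots,1,q^{-1})\in G(\Q_q)$. Its degree is $pq^{n-1}\leq Q$. Fix a bounded, compactly supported, $K$-invariant function $\chi_0$ on $X$ with integral one, and decompose
\begin{displaymath}
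\Psi\cdot R(a)\Psi=m_{pq}\chi_0+Y^2\Phi_{pq},\qquad m_{pq}=\langle R(a)\Psi,\Psi\rangle.
\end{displaymath}
By \eqref{mean} and \eqref{mixing} we have $m_{pq}\ll Y^{-2/3}+Y^2P^{-1/3}\ll Y^{-2/3}$, and $\Phi_{pq}$ satisfies the hypotheses of Lemma \ref{variance}(b). Since $\chi_0$ is $K$-invariant,
\begin{displaymath}
\sigma_{pq}\langle\chi_0R(a)u_f,u_f\rangle=\sigma_{pq}\langle\chi_0A_au_f,u_f\rangle=\bigl(\lambda_f(p)\overline{\lambda_f(q)}-\varrho_p\delta_{p=q}\bigr)\langle\chi_0u_f,u_f\rangle.
\end{displaymath}
It follows that
\begin{displaymath}
\mathcal M_f(p,q)\ll Y^2\delta_{p=q}+Y^{-2/3}|\lambda_f(p)\lambda_f(q)|+Y^2P^{n-1}|\langle\Phi_{pq}R(a_{pq})u_f,u_f\rangle|.
\end{displaymath}
By Lemma \ref{variance}(b), all but $O(T^dP^{2n}Q^{-1/2})=O(T^d/P)$ forms $f$ satisfy
\begin{displaymath}
\sum_{p,q\sim P}|\langle\Phi_{pq}R(a_{pq})u_f,u_f\rangle|^2\leq P^{2-2n}.
\end{displaymath}
For these forms the right hand side of \eqref{amp} is $O(Y^2\pi_P^{3/2}+Y^{-2/3}\pi_P^2)$. The second term dominates because $\pi_P\gg Y^7$. This gives \eqref{goal} and completes the proof.

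\section{Proofs of Theorems 2 and 3}

We consider functions $\phi$ on $G(\A)$ with $\phi(uxk)=\psi(u)\phi(x)$ for $u\in N(\A)$ and $k\in K$, with the inner product of $L^2(N(\A)\backslash G(\A))$. We call $\phi$ \emph{high} if it is bounded, compactly supported modulo $N(\A)$, and supported where $T^{1/4}\leq y_i\leq T^3$ for all $i$. Its Poincar\'e series is
\begin{displaymath}
F_\phi(x)=\sum_{\gamma\in N(\Q)\backslash G(\Q)}\phi(\gamma x).
\end{displaymath}
A lattice has at most one flag with strictly increasing Gram-Schmidt lengths, since the first line of such a flag contains all the shortest vectors and one can continue in the quotient. Hence $B(\Q)\backslash\{x\mid y_i>1\text{ for all }i\}$ embeds in $X$. Moreover no non-trivial diagonal element of $G(\Q)$ fixes $\psi$. Unfolding therefore gives
\begin{equation}\label{isometry}
\langle F_\phi,F_{\phi'}\rangle=\langle\phi,\phi'\rangle\quad\text{for high }\phi,\phi'.
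\end{equation}

We use two local facts. At infinity, the transform $\hat\phi(\mu)=\int\phi\overline{W_\mu}\,d^*y$ satisfies the Plancherel formula \cite[Ch.\ 15]{Wa}, \cite{GK}
\begin{displaymath}
\int|\phi|^2d^*y=\int_{\mathfrak a}|\hat\phi|^2d_{\rm spec}\mu,\qquad d_{\rm spec}\mu=c_n'\prod_{j<k}\Bigl|\frac{\GR(1+\mu_j-\mu_k)}{\GR(\mu_j-\mu_k)}\Bigr|^2|d\mu|,
\end{displaymath}
and it turns convolution with a bi-$K_\infty$-invariant kernel into multiplication by the spherical transform of the kernel. If that transform has exponential type $M$, the convolution enlarges the support by at most $\sqrt2M$ in each $\log y_i$. At a prime $p$, let $e_{p,\lambda}$ be the function supported on $N(\Q_p)p^\lambda K_p$ with value $\delta_B^{1/2}(p^\lambda)$ at $p^\lambda$, where $\lambda$ is a dominant coweight of $G$. These functions are orthonormal. By Shintani's formula \cite{Sh}, the Hecke operator with Satake transform $s_\lambda(z^{-1})$ maps $e_{p,0}$ to $e_{p,\lambda}$, where $s_\lambda$ is the Schur polynomial.

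Let $\phi_\infty$ be the restriction of $D^{1/2}W_\nu$ to $\Omega$, extended by zero. The functions $D^{1/2}W_\nu$ and $\tilde D^{1/2}W_\nu$ have norm $\asymp1$, and their transforms are $S$ and $\bar S$. Lemma \ref{whit}, \eqref{size} and Cauchy-Schwarz give
\begin{equation}\label{trunc}
\|\phi_\infty-D^{1/2}W_\nu\|\ll T^{-c},\qquad\hat\phi_\infty(\mu)=S(\mu)\bigl(1+O(T^{-c})\bigr)\quad(\|\mu-\nu\|\leq\Delta).
\end{equation}
Put
\begin{equation}\label{omega}
h(\mu)=\sum_{w\in S_n}\kappa(w\mu-\nu)^{\lfloor(\log T)/20\rfloor},\qquad\omega(g)=\frac{h(\mu_g)|S(\mu_g)|^2}{\|g\|^2}.
\end{equation}
By \eqref{nontemp} and the decay of $\kappa$, we have $h(\mu)\ll T^{-c}$ for every unitary parameter $\mu$ that is not within $\Delta$ of a permutation of $\nu$. Near $\nu$ the measure $|S|^2d_{\rm spec}\mu$ is comparable with Lebesgue measure, so
\begin{equation}\label{I}
I:=\int_{\mathfrak a}h|S|^2d_{\rm spec}\mu\asymp(\log T)^{-(n-1)/2}.
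\end{equation}
Let $\phi_0=\phi_\infty\prod_pe_{p,0}$, and let $\phi_1$ be its convolution with the kernel whose spherical transform is $h$. Both functions are high. We denote their Poincar\'e series by $F_0$ and $F_1$. They have norm $O(1)$, and for $g\in\F$
\begin{equation}\label{coeff}
\langle F_0,g\rangle=\hat\phi_\infty(\mu_g),\qquad\langle F_1,g\rangle=h(\mu_g)\hat\phi_\infty(\mu_g).
\end{equation}

The next lemma removes the continuous spectrum. It also removes the cusp forms with small adjoint $L$-value at $s=1$, whose existence we cannot rule out.

\begin{lemma}\label{cuspidal}
There are $J=J(n)$ and a subset $\mathcal G\subseteq\F$ such that $\|g\|^2\gg(\log T)^{-J}$ for all $g\in\mathcal G$, and $F_1$ is at distance $O(T^{-c})$ from the span of $\mathcal G$.
\end{lemma}

\textbf{Proof.} Each point of the spectrum of $L^2(X/K)$ has an archimedean parameter $\mu$ and Satake parameters $z_p$. The part of $F_1$ on which $\mu$ is not within $\Delta$ of a permutation of $\nu$ has norm $O(T^{-c})$. On the remaining part $\mu$ is tempered.

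Let $V(w,z)$ be a fixed Laurent polynomial, symmetric in $w$ and in $z$, whose mean over $z\in SU(n)$ vanishes for all $w$. Write $V=\sum_{\lambda\neq0}v_\lambda(w)s_\lambda(z^{-1})$. The convolution operator with symbol $h(\mu)\sum_{p\sim P}V(p^\mu,z_p)$ maps $\phi_0$ to
\begin{displaymath}
\sum_{p\sim P}\sum_{\lambda\neq0}\phi_{p,\lambda}\,e_{p,\lambda}\prod_{q\neq p}e_{q,0},\qquad\hat\phi_{p,\lambda}(\mu)=h(\mu)v_\lambda(p^\mu)\hat\phi_\infty(\mu).
\end{displaymath}
The summands are orthogonal and have norm $O(1)$. They are high if $P\leq T^{c_3}$, where $c_3>0$ depends only on $n$ and $V$. So by \eqref{isometry} the image of $F_0$ has squared norm $O(\pi_P)$. Consequently
\begin{equation}\label{cheb}
\text{the part of $F_1$ on which }\Bigl|\sum_{p\sim P}V(p^\mu,z_p)\Bigr|\gg\pi_P\text{ has norm }O(\pi_P^{-1/2}).
\end{equation}
We apply this to two polynomials, with a common value of $c_3$.

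Following \cite{LV}, put
\begin{displaymath}
V_0(w,z)=\prod_{\mathcal I,\mathcal J}\bigl(2-w_{\mathcal I}z_{\mathcal J}-w_{\mathcal I}^{-1}z_{\mathcal J}^{-1}\bigr),
\end{displaymath}
where $\mathcal I,\mathcal J$ run over the non-empty proper subsets of $\{1,\ldots,n\}$ and $w_{\mathcal I}=\prod_{i\in\mathcal I}w_i$. By Langlands' theory, the parameters of a point in the non-cuspidal spectrum are induced from an everywhere unramified cuspidal representation of a proper Levi subgroup. The central character of its first factor is $|.|^s$ for some $s\in\mathbb C$. Hence $V_0(p^\mu,z_p)=0$ at such a point, for every $p$. On the other hand, if $|w_i|=1$ for all $i$, then $V_0(w,.)$ is non-negative and not identically zero on $SU(n)$. By compactness its mean $v_0(w)$ is bounded away from zero. Taking $V=V_0-v_0$ and $P=T^{c_3}$ in \eqref{cheb}, we see that the non-cuspidal part of $F_1$ has norm $O(T^{-c})$.

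Next take $V={\rm tr}(z)\,{\rm tr}(z^{-1})-1$, whose value at a cusp form $g$ is $|\lambda_g(p)|^2-1$. Let $P=T^{c_3/2}$ and $J=\lceil4d/c_3\rceil$, and let $\mathcal G$ be the set of $g\in\F$ that are typical at $2^jP$ for all $1\leq j\leq J$. By \eqref{cheb}, the part of $F_1$ on $\F\setminus\mathcal G$ has norm $O(T^{-c})$.

It remains to bound $\|g\|$ from below for $g\in\mathcal G$. The Dirichlet coefficients $\beta(m)$ of $L(g\times\bar g,s)$ are non-negative and multiplicative, and $\beta(p)=|\lambda_g(p)|^2$. Put $H=P^J\geq T^{2d}$. Keeping only the integers $m=p_1\cdots p_J$ with $p_j\sim2^jP$, and using the convexity bound on $\Re s=1/2$, we find
\begin{displaymath}
\frac{H}{(\log T)^J}\ll\sum_m\beta(m)e^{-m/H}=H\,\underset{s=1}{\rm res}\,L(g\times\bar g,s)+O\bigl(H^{1/2}T^{d/2+\varepsilon}\bigr).
\end{displaymath}
The error term is negligible, and the claim follows from \eqref{norm}. \qed\\

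Let $\mathcal H$ be either $\mathcal G$ or $\F$. We compute $\langle F_0,F_1\rangle$ once by \eqref{isometry} and the Plancherel formula, and once by Lemma \ref{cuspidal} and \eqref{coeff}. In view of \eqref{trunc}, this gives
\begin{equation}\label{zeroth}
\sum_{g\in\mathcal H}\omega(g)=I+O(T^{-c}).
\end{equation}
For $g\in\mathcal G$ we have
\begin{equation}\label{weight}
\omega(g)\ll T^{-d}(\log T)^J,
\end{equation}
and the lower bound in \eqref{count} follows from \eqref{I}. Bessel's inequality for $F_0$ gives $\sum_{g\in\F}\|g\|^{-2}\ll T^d$, and the upper bound follows from \eqref{norm}. So far $\nu$ has been an arbitrary generic point.\\

Now suppose that $\nu=\mu_f$. By Lemma \ref{eis}, on the support of $F_1$ we have
\begin{displaymath}
E=\xi(n/2)\bigl(D^{1/2}+\tilde D^{1/2}\bigr)\bigl(1+O(T^{-1/9})\bigr).
\end{displaymath}
The error contributes $O(T^{-1/9}\|Ef\|)$ to $\langle Ef,F_1\rangle$, and $\|Ef\|\ll T^\varepsilon$ by \eqref{Ef}. The main term is left $N(\A)$-invariant, so unfolding replaces $f$ by $W_f$. Each finite place contributes the factor $1$, and the Plancherel formula together with \eqref{trunc} gives
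\begin{displaymath}
\langle Ef,F_1\rangle=\xi(n/2)\int_{\mathfrak a}(S+\bar S)\,h\bar S\,d_{\rm spec}\mu+O(T^{-c}).
\end{displaymath}
On the other hand, by Lemma \ref{cuspidal} and \eqref{coeff},
\begin{displaymath}
\langle Ef,F_1\rangle=\sum_{g\in\mathcal H}\frac{\langle Ef,g\rangle}{\|g\|^2}\,h(\mu_g)\overline{\hat\phi_\infty(\mu_g)}+O(T^{-c}).
\end{displaymath}
The absolute values of the terms add up to at most $\|Ef\|\,\|F_1\|$, so \eqref{trunc} allows us to replace $\hat\phi_\infty$ by $S$. Inserting \eqref{unfold}, we arrive at
\begin{equation}\label{first}
\sum_{g\in\mathcal H}\omega(g)L(f\times\bar g,1/2)=\zeta(n/2)\int_{\mathfrak a}\Bigl(1+\frac{\bar S}{S}\Bigr)h|S|^2d_{\rm spec}\mu+O(T^{-c}).
\end{equation}
Near $\nu$ we have $h(\mu)\ll T^{-c\|\mu-\nu\|^2}$. By \eqref{phase} the right hand side of \eqref{first} is therefore $(2\zeta(n/2)+O((\log T)^{-1/2}))I$. Taking $\mathcal H=\F$ and comparing with \eqref{zeroth}, we obtain Theorem \ref{thm3}.\\

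For Theorem \ref{thm2} we take $\mathcal H=\mathcal G$, and let $\mathcal N$ be the set of $g\in\mathcal G$ with $|L(f\times\bar g,1/2)|\geq1$. By \eqref{zeroth} the other forms contribute at most $(1+o(1))I$ to \eqref{first}, while the whole sum is $(2\zeta(n/2)+o(1))I$. Bessel's inequality and \eqref{unfold} show that $\sum_g\omega(g)|L(f\times\bar g,1/2)|^2\ll\|Ef\|^2$. Hence, by Cauchy-Schwarz, \eqref{Ef} and \eqref{weight},
\begin{displaymath}
I^2\ll\Bigl(\sum_{g\in\mathcal N}\omega(g)|L(f\times\bar g,1/2)|\Bigr)^2\ll\|Ef\|^2\sum_{g\in\mathcal N}\omega(g)\ll\mathcal{L}_f(\log T)^{J+2}\,\frac{|\mathcal N|}{T^d}.
\end{displaymath}
By \eqref{I} this proves Theorem \ref{thm2} with $A=J+n+1$.

\end{document}
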